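\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\renewcommand{\P}{{\cal P}}
\newcommand{\M}{{\cal M}}
\newcommand{\N}{{\cal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ftrs}{\textsc{FTRS}}
\newcommand{\ftro}{\textsc{FTRO}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\title{Pairwise Reachability Preservers with and without Failures:\\ Closing Most of the Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many edges of an $n$-vertex directed graph must be kept to preserve reachability between a set $\P$ of vertex pairs after up to $k$ edge failures. Large polynomial gaps remain even for $k\le 2$. For $|\P|=n$, the best lower bound for $k=0$ and $k=1$ is $n^{7/6}$, while the known upper bounds exceed $n^{5/4}$ for $k=0$ and equal $n^{3/2}$ for $k=1$. We remove most of these gaps with one extremal theorem about paths whose edges lie in small cuts. Our results are as follows.
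\begin{itemize}
\item For $|\P|=n^\alpha$ with $\frac12\le\alpha\le2$, there is a preserver resilient to a single failure with $n^{\varphi(\alpha)+o(1)}$ edges, where $\varphi(\alpha)=\frac15\big(4+4\alpha-2\sqrt{3\alpha-1-\alpha^2}\big)$. In particular, $n^{6/5+o(1)}$ edges suffice for $n$ pairs. The bound is within a factor $n^{0.036}$ of optimal for every $|\P|$. For every $\frac12<\alpha<2$ it is polynomially smaller than the previous bounds, including those for preservers that tolerate no failure at all.
\item For dual failures, we improve the $O(n^{4/3}|\P|^{1/3})$ bound of Chakraborty, Chatterjee and Choudhary [ICALP'22]. The new bound is $n^{26/17+o(1)}$ for $n$ pairs, and it is within a factor $n^{0.03}$ of optimal whenever $|\P|\ge n$. We also improve their bound for every fixed $k\ge3$.
\item Dual fault-tolerant preservers can require $\Omega(n|\P|)$ edges for $|\P|=O(n^{1/6})$. So they cannot always be as small as dual fault-tolerant oracles.
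\end{itemize}
\end{abstract}

\section{Introduction}

A network that is prone to failures can often be replaced by a much sparser one, if only some of its connections matter. We consider the most basic such requirement in a directed graph, namely reachability between prescribed pairs of vertices. We state our results for edge failures. The upper bounds extend to vertex failures by the usual splitting of each vertex into an edge. The number $k$ of failures is a constant throughout.

\subsection{Reachability Preservers}

\begin{definition}[$\ftrs$]
Let $G=(V,E)$ be a directed graph and $\P\subseteq V\times V$. A subgraph $H$ is a \emph{$k$-fault-tolerant reachability subgraph}, written $k$-$\ftrs(G,\P)$, if for all $(s,t)\in\P$ and all sets $F$ of at most $k$ edges, $H\setminus F$ has an $s$--$t$ path whenever $G\setminus F$ has one. It is \emph{minimal} if it loses this property when any edge is removed.
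\end{definition}

Let $n=|V|$ and $p=|\P|$. The case $k=0$ is the reachability preserver problem of Abboud and Bodwin~\cite{AB18}. They proved an upper bound of $O(n+(np)^{2/3})$ and, for each integer $D\ge1$, a lower bound of
\begin{equation}\label{eq:lb}
\Omega\big(n^{2/(D+1)}p^{(D-1)/D}\big).
\end{equation}
Bodwin, Hoppenworth and Trabelsi~\cite{BHT23} improved the upper bound to $O(n^{3/4}p^{1/2}+n^{5/8}p^{11/16}+n)$, and Bodwin and Le~\cite{BL24} lowered the second term further.

Less is known under failures. For $k=1$, the best upper bound is $O(n+\min\{p\sqrt n,\,n\sqrt p\})$, due to Chakraborty and Choudhary~\cite{CC20}. For $k=2$, Chakraborty, Chatterjee and Choudhary~\cite{CCC22} proved the bounds $O(n^{4/3}p^{1/3})$ and $\Omega(n\sqrt p)$. They also proved $\widetilde O(n^{2k/(k+1)}p^{1/(k+1)})$ for general $k$, and they asked for the optimal size.

Our bounds are expressed through the function
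\[
\varphi(\alpha)=\frac{4+4\alpha-2\sqrt{3\alpha-1-\alpha^2}}{5}\qquad\Big(\frac12\le\alpha\le2\Big),
\]
extended by $\varphi(\alpha)=1$ for $\alpha<\frac12$ and $\varphi(\alpha)=2$ for $\alpha>2$.

\begin{theorem}[Upper Bound on 0-$\ftrs$ and 1-$\ftrs$]\label{thm:main}
Let $k\in\{0,1\}$. For any $n$-vertex directed graph $G$ and any set $\P$ of $n^\alpha$ pairs, every minimal $k$-$\ftrs(G,\P)$ has at most $n^{\varphi(\alpha)+o(1)}$ edges.
\end{theorem}

A minimal $k$-$\ftrs$ can be found in polynomial time by deleting edges greedily, so all our upper bounds are constructive. For every $\alpha$, the value $\varphi(\alpha)$ exceeds the best exponent in \eqref{eq:lb} by less than $0.036$.\footnote{The function $\varphi$ is convex, and the best exponent in \eqref{eq:lb} is piecewise linear with breakpoints $\alpha=2D/(D+2)$. For $D\le8$ the largest difference at a breakpoint is $0.0352$, at $\alpha=2/3$. For $\alpha\ge8/5$ we have $\varphi(\alpha)-\alpha<0.035$.}

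The remaining gap has a simple description. Suppose a minimal preserver has $m$ edges, and put $\ell=m/p\ge1$ and $d=m/n\ge n^{\Omega(1)}$. Theorem~\ref{thm:main} says that
\[
n^{1+o(1)}\ \ge\ d\,\ell^2\cdot 2^{\,2\sqrt{\log\ell\,\log d}} .
\]
When $(D-1)^2\log\ell=2\log d$, the graphs behind \eqref{eq:lb} have $n=O\big(d\,\ell^2\cdot2^{\,2\sqrt{2\log\ell\,\log d}}\big)$. So the two bounds have the same form and differ by a factor $\sqrt2$ in the last exponent.

The same method handles more failures.

\begin{theorem}[Upper Bound on $k$-$\ftrs$]\label{thm:k}
Let $k\ge2$ and $|\P|=n^\alpha$. For every $\gamma\in[0,1]$, every minimal $k$-$\ftrs(G,\P)$ has at most
\[
n^{o(1)}\big(n^{2-\gamma}+n^{\varphi(\alpha+(k-1)\gamma)}\big)
\]
edges. For $k=2$ and $\frac15\le\alpha\le2$, this gives $n^{\varphi_2(\alpha)+o(1)}$ edges, where
\[
\varphi_2(\alpha)=\frac{22+8\alpha-2\sqrt{2+3\alpha-\alpha^2}}{17}.
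\]
\end{theorem}

For $\frac15<\alpha<2$, this dual failure bound is polynomially below both $np$ and $n^{4/3}p^{1/3}$. For $\alpha\ge1$, it is within $n^{0.03}$ of the lower bound $\Omega(n\sqrt p)$. The general bound of~\cite{CCC22} corresponds to replacing $\varphi(a)$ by $1+a/2$ in Theorem~\ref{thm:k}. Since $\varphi(a)<1+a/2$ for $0<a<2$, we improve that bound for every $k$. Table~\ref{tab} compares the results for $n$ pairs.

\begin{table}[ht]
\centering
\def\arraystretch{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Failures} & \textbf{Previous upper bound} & \textbf{New upper bound} & \textbf{Lower bound}\\ \hline
None & $n^{21/16}$ \cite{BHT23}, refined in \cite{BL24} & $n^{6/5+o(1)}$ & $n^{7/6}$ \cite{AB18}\\ \hline
Single & $n^{3/2}$ \cite{CC20} & $n^{6/5+o(1)}$ & $n^{7/6}$ \cite{AB18}\\ \hline
Dual & $n^{5/3}$ \cite{CCC22} & $n^{26/17+o(1)}$ & $n^{3/2}$ \cite{CCC22}\\ \hline
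\end{tabular}
\caption{Size of pairwise reachability preservers for $|\P|=n$.}
\label{tab}
\end{table}

\subsection{Sensitivity Oracles}

A $k$-$\ftro(G,\P)$ is a data structure that decides, for $(s,t)\in\P$ and $|F|\le k$, whether $G\setminus F$ has an $s$--$t$ path. By~\cite{CCC22}, the bound \eqref{eq:lb} also holds for the number of bits in a 1-$\ftro$, whatever its query time. Storing the subgraph from Theorem~\ref{thm:main} gives a 1-$\ftro$ of $n^{\varphi(\alpha)+o(1)}$ bits, which is queried by graph search. So when query time is unrestricted, the size of a 1-$\ftro$ is now also known up to a factor $n^{0.036}$.

For dual failures, \cite{CCC22} gave an oracle of size $O(n\sqrt p)$ and posed the problem of closing the gap between oracles and preservers. We show that part of this gap is inherent.

\begin{theorem}[Lower Bound on 2-$\ftrs$]\label{thm:lb}
For all positive integers $n,p$ with $n\ge10p^6$, there is an $n$-vertex directed acyclic graph $G$ and a set $\P$ of $p$ pairs such that every $2$-$\ftrs(G,\P)$ has $\Omega(np)$ edges.
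\end{theorem}

\subsection{Related Work}

For a single source, Baswana, Choudhary and Roditty~\cite{BCR16} showed that the optimal size of a $k$-$\ftrs$ is $\Theta(2^kn)$. Hoppenworth, Saranurak and Wang~\cite{HSW25} gave fault-tolerant strong connectivity preservers of near-linear size, and Anand, Saranurak and Wang~\cite{ASW26} gave strong connectivity oracles of almost-linear size. For the related problem of distance preservers, see~\cite{CE06} and the recent work~\cite{CCTY26}.

The closest work to our main argument is~\cite{BHT23}. It shows that the case $k=0$ is equivalent to the extremal problem for path systems without bridges, and it obtains upper bounds by counting short bridges. Our path systems extend theirs to the setting with failures.

We borrow several other ideas. Labelling each vertex by its ancestor of lowest random rank goes back to Cohen~\cite{Coh97}, and related random partitions are used in parallel reachability~\cite{Fin18}. The combination of a well-connected component with the anti-isolation lemma in Section~\ref{sec:thin} is modelled on~\cite{HSW25}. The separate treatment of long and short surviving paths in Theorem~\ref{thm:k} follows~\cite{CCC22}. Our alternation between shortening paths and restricting their directions is inspired by induction on scales in harmonic analysis~\cite{BG11} and by density increments for points in convex position~\cite{PZ24}. Theorem~\ref{thm:lb} combines the lattice graphs of~\cite{Hes03,CE06} with the selector paths of~\cite{CCC22}.

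\subsection{Technical Overview}

\paragraph*{Critical path systems.} Every edge of a minimal preserver lies in a small cut that some demand path crosses exactly once. We charge the edge to such a path. Suppose each path is charged $\ell$ edges and each vertex is the head of $d$ charged edges. We want to bound the number $n$ of vertices from below.

We choose a counterexample that is extremal for a suitable potential. In it, a subsystem with paths shorter by a factor $A$ and degrees smaller by a factor $B$ must still have about $nA^{-(2+\eta)}B^{-(1+\xi)}$ vertices. The exponents $\eta$ and $\xi$ come from the gradient of the potential, and they satisfy $\eta\xi<1$. The rest of the proof shows that $\eta\xi\ge1$.

\paragraph*{Removing failures and cycles.} When $k\ge1$, the paths need not be unique, and cycles cannot simply be contracted. We delete a few edges so that no further $k+1$ deletions change the reachability relation much. After that, a typical path has a long piece that is \emph{thin}: few vertices are both reachable from its start and able to reach its end. Thinness replaces uniqueness for the rest of the argument.

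\paragraph*{Two ways to shrink a system.} Fix a scale $\rho$. We cut the reachability order into about $\rho$ layers, and we cut each layer into order intervals. This shortens the paths by a factor of about $\rho$. By extremality, a typical interval has at least $n\rho^{-(2+\eta)}$ vertices.

Next we thicken each path using the intervals it passes through. The thickened path has size $\mu\ge n\rho^{-(1+\eta)}$. By thinness, all thickened paths through a vertex $x$ lie in the boundary of the set reachable from $x$, and this boundary has only $n/\rho$ vertices. So the paths through $x$ can be sorted into $B=n/(\rho\mu)\le\rho^\eta$ bundles. Each bundle is a subsystem with long paths, degree $d/B$ and about $\mu$ vertices. Extremality now gives $\rho\le B^\xi\le\rho^{\eta\xi}$.

\subsection{Conclusion}

Our bounds are not tight. The main open problem is whether the factor $\sqrt2$ can be recovered. That would determine the optimal exponent for $k\le1$ at infinitely many values of $\alpha$. We also do not know whether a 1-$\ftro$ of size $n^{\varphi(\alpha)+o(1)}$ can have small query time.

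\section{Preliminaries and Tools}

Graphs are finite and directed, and the input graph has no parallel edges. We use the following notation.
\begin{itemize}
\item $H\setminus F$: the graph $H$ without the edges of $F$.
\item $[r]$: the set $\{1,\dots,r\}$.
\item $\dn x$ and $\up x$: the sets $\{y:y\le x\}$ and $\{y:y\ge x\}$ in a finite preorder $(X,\le)$.
\item $[x,z]$: the interval $\up x\cap\dn z$.
\item A \emph{chain}: a sequence $x_1\le x_2\le\cdots$ in the preorder.
\end{itemize}

\begin{theorem}[\cite{BCR16}]\label{thm:bcr}
For every vertex $h$ of an $n$-vertex directed graph $G=(V,E)$, there are a $k$-$\ftrs(G,\{h\}\times V)$ and a $k$-$\ftrs(G,V\times\{h\})$ with at most $2^kn$ edges each.
\end{theorem}

\paragraph*{Anti-isolation.} The next lemma appears in~\cite{PW18} with a weaker bound.

\begin{lemma}[\cite{HSW25}]\label{lem:anti}
Let $x,y_1,\dots,y_r$ be vertices of a directed graph $H$, and let $F_1,\dots,F_r$ be sets of at most $K$ edges each. Suppose that $x$ reaches $y_j$ in $H\setminus F_i$ if and only if $i=j$. Then $r\le2^K$.
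\end{lemma}

\begin{lemma}\label{lem:local}
Let $x$ be a vertex and $X$ a vertex set in a directed graph. Consider all sets $S\ni x$ that have at most $K$ leaving edges and satisfy $|S\cap X|\le a$. Let $W$ consist of the vertices of $X$ that are reachable from $x$ inside some such $S$. Then $|W|\le(2^K+1)^2a$.
\end{lemma}

\begin{proof}
Let $r=2^K+1$ and suppose that $|W|>r^2a$. Choose $y_1,\dots,y_r\in W$ independently and uniformly, and let $S_i$ be a fixed witness set for $y_i$. For $i\ne j$ we have $\Pr[y_j\in S_i]\le a/|W|$. So in some outcome, $y_j\notin S_i$ for all $i\ne j$. Taking $F_i$ to be the set of edges leaving $S_i$ contradicts Lemma~\ref{lem:anti}.
\end{proof}

\paragraph*{Partition into intervals.}

\begin{lemma}\label{lem:cells}
Let $Y$ be a subset of a preorder on $n$ elements, and consider $r$ chains in $Y$. Then $Y$ can be partitioned into cells such that
\begin{enumerate}
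\item each cell is contained in an interval $[w,w']$ with $w,w'\in Y$, and
\item at most $r(1+2\ln n)$ pairs of a chain and a cell intersect.
\end{enumerate}
\end{lemma}

\begin{proof}
Rank $Y$ by a random permutation. Label $x\in Y$ by the lowest-ranked element $w$ of $Y\cap\dn x$ and the lowest-ranked element $w'$ of $Y\cap\up x$. The cells are the label classes.

Along a chain, the sets $D_j=Y\cap\dn x_j$ increase. The label $w$ changes at step $j$ with probability $1-|D_{j-1}|/|D_j|\le\ln(|D_j|/|D_{j-1}|)$. So it changes at most $\ln n$ times in expectation. The same holds for $w'$.
\end{proof}

\section{From Preservers to Critical Path Systems}\label{sec:systems}

\begin{definition}
An edge $e$ of a simple path $\pi$ in $H$ is \emph{$k$-critical} for $\pi$ if there is a set $F$ of at most $k$ edges, none of them on $\pi$, such that the start of $\pi$ does not reach its end in $H\setminus(F\cup\{e\})$.
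\end{definition}

Let $S_e$ be the set reachable from the start of $\pi$ in $H\setminus(F\cup\{e\})$. At most $k+1$ edges leave $S_e$. The part of $\pi$ up to the tail of $e$ lies inside $S_e$, and the part from the head of $e$ onwards lies outside $S_e$. The edge $e$ is also $k$-critical for every subpath of $\pi$ that contains it.

\begin{definition}
A \emph{$k$-system} consists of a directed graph $H$ and a nonempty family of simple paths in $H$, called \emph{routes}. Each route has a nonempty set of \emph{marks}, which are $k$-critical edges for that route. No edge is a mark of two routes. The \emph{point} of a mark is its head. If there are $m$ marks, $p$ routes and $n$ distinct points, then the system has \emph{length} $m/p$ and \emph{degree} $m/n$.
\end{definition}

Only the points are counted, so $H$ may have many more vertices. Any nonempty set of marks forms a \emph{subsystem}, in which routes without marks are dropped. We may also split a route into subpaths.

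\begin{lemma}\label{lem:hub}
Let $h$ and $x$ be vertices. At most $2^{k+1}$ marks with head $x$ belong to routes that visit $h$ before $x$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_r$ be these marks. Then $h\in S_{e_i}$ and $x\notin S_{e_i}$ for each $i$. Subdivide each $e_j$ by a new vertex $y_j$. Define $F_i$ to contain the second half of $e_i$ and every other edge leaving $S_{e_i}$, where for a subdivided edge we take its first half.

After $F_i$ is deleted, $h$ reaches $y_i$ along the route of $e_i$. For $j\ne i$, either the tail of $e_j$ lies outside $S_{e_i}$ or the first half of $e_j$ has been deleted. So $h$ does not reach $y_j$. Lemma~\ref{lem:anti} now applies with $K=k+1$.
\end{proof}

In a system of length at least $2$, at least half of the marks follow another point on their route. Lemma~\ref{lem:hub} therefore gives
\begin{equation}\label{eq:base}
m\le2^{k+2}n^2 .
\end{equation}

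The following is our main technical result. We prove it in Sections~\ref{sec:extremal}--\ref{sec:main}.

\begin{theorem}\label{thm:system}
Fix $k\ge0$ and $0<c<\frac12$. For all sufficiently large $q$, all $\lambda\in[0,1]$ and all $\delta\in[c,1]$, every $k$-system of length at least $2q^\lambda$ and degree at least $q^\delta$ has at least
$q^{\,2\lambda+\delta+2\sqrt{\lambda\delta}-5c}$ points.
\end{theorem}

\begin{corollary}\label{cor:system}
A $k$-system with at most $n^\alpha$ routes in an $n$-vertex graph without parallel edges has at most $n^{\varphi(\alpha)+o(1)}$ marks.
\end{corollary}

\begin{proof}
We may assume that $\frac12\le\alpha\le2$. For $x\ge\max\{1,\alpha\}$, put
\[
\Gamma(x)=2(x-\alpha)+(x-1)+2\sqrt{(x-\alpha)(x-1)} .
\]
This function increases with slope at least $3$. Solving a quadratic equation shows that $\Gamma(x)=1$ exactly at $x=\varphi(\alpha)$.

Suppose there are $n^x$ marks, and fix $c>0$. If $x\le\max\{1,\alpha\}+c$, then $x\le\varphi(\alpha)+c$. Otherwise, apply Theorem~\ref{thm:system} with $q=n$, $\lambda=x-\alpha-\log_n2$ and $\delta=x-1$. This gives $\Gamma(x)\le1+5c+o(1)$, so $x\le\varphi(\alpha)+2c$ for large $n$.
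\end{proof}

\paragraph*{Choosing the routes.} Let $H$ be a minimal $k$-$\ftrs(G,\P)$. Every edge $e$ of $H$ has a \emph{witness} $(s,t,F)$. This means that $(s,t)\in\P$, $|F|\le k$, and $s$ reaches $t$ in $H\setminus F$ but not in $H\setminus(F\cup\{e\})$. The edge $e$ lies on every $s$--$t$ path of $H\setminus F$ and is $k$-critical for each such path. We can therefore mark $e$ on any route that is such a path.

We also use a standard consequence of Menger's theorem. If $s$ reaches $t$, then there are two $s$--$t$ paths that share only $s$--$t$ cut-edges. One of the two survives any single failure that does not separate $t$ from $s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take these two paths in $H$ as routes, for each connected pair in $\P$. Every edge of $H$ can be marked on one of these at most $2n^\alpha$ routes. Now apply Corollary~\ref{cor:system}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
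Let $L=n^\gamma$ and fix a witness $(s,t,F)$ for each edge. Call the edge \emph{long} if the $s$--$t$ distance in $H\setminus F$ exceeds $L$.

Choose one surviving path for each long edge. Some set of $O((n/L)\log n)$ vertices meets all these paths. If the path chosen for $e$ visits $h$, then the two subgraphs of $H$ given by Theorem~\ref{thm:bcr} for $h$ together contain an $s$--$t$ walk avoiding $F$. So they contain $e$. Hence there are $O(n^2\log n/L)$ long edges.

For the other edges, we run the following procedure for each $(s,t)\in\P$, starting from $F'=\emptyset$.
\begin{enumerate}
\item If the $s$--$t$ distance in $H\setminus F'$ exceeds $L$, stop.
\item If $|F'|=k-1$, add as routes two $s$--$t$ paths of $H\setminus F'$ that share only cut-edges, and stop.
\item Otherwise, add a shortest $s$--$t$ path of $H\setminus F'$ as a route, and recurse on $F'\cup\{f\}$ for each of its edges $f$.
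\end{enumerate}
This produces $O(L^{k-1})$ routes per pair. Given the witness $(s,t,F)$ of an edge that is not long, we follow the recursion while keeping $F'\subseteq F$, and we eventually find a route that avoids $F$. Corollary~\ref{cor:system} then gives the first claim.

For $k=2$, we choose $\gamma$ so that $x=2-\gamma$ satisfies $x=\varphi(\alpha+2-x)$. This is the equation
\[
5x-2\alpha-6+2\sqrt{(2x-\alpha-2)(x-1)}=0,
\]
whose solution is $x=\varphi_2(\alpha)$.
\end{proof}

\section{An Extremal Counterexample}\label{sec:extremal}

Suppose that Theorem~\ref{thm:system} fails for some $k$ and $c$ and for arbitrarily large $q$. We fix $\eps>0$ sufficiently small in terms of $k$ and $c$. We then take $q$ sufficiently large in terms of $k$, $c$ and $\eps$.

Constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$ and $c$. We write
\[
a\lesssim b\quad\text{for}\quad a\le q^{O(\eps^2)}\,b .
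\]
This notation absorbs any power of $\log q$ and any constant that depends on $\eps$. It does not absorb $q^{\Omega(\eps)}$.

\paragraph*{Choice of parameters.} For $(\lambda,\delta)\in[0,1]\times(0,1]$, let $q^{f(\lambda,\delta)}$ be the least number of points in a $k$-system of length at least $2q^\lambda$ and degree at least $q^\delta$. We put $f=\infty$ if there is no such system. Define
\[
g(\lambda,\delta)=(2-c)\lambda+\delta+2\sqrt{\lambda\delta}-\frac{\beta}{\delta},\qquad\text{where }\beta=\frac{c^9}{2048}.
\]
By our assumption, $\inf(f-g)<-3c$. The infimum is finite because $f\ge0$ and $g\le5$. Fix $(\lambda,\delta)$ at which $f-g$ is less than $-3c$ and within $\eps^2$ of its infimum.

At this point we have $0\le f<g\le5$, so $\delta>\beta/5$. By \eqref{eq:base} we also have $f\ge\delta-c$, so $\lambda>c^2/16$. Define $\eta$ and $\xi$ by $\nabla g(\lambda,\delta)=(2+\eta,\,1+\xi)$, that is,
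\[
\eta=\sqrt{\delta/\lambda}-c,\qquad \xi=\sqrt{\lambda/\delta}+\beta/\delta^2 .
\]
Then $-\frac12\le\eta\le O(1)$ and $0\le\xi\le O(1)$. We claim that
\begin{equation}\label{eq:etaxi}
\eta\xi\le1-c^2/8 .
\end{equation}
This is clear if $\eta\le0$. Otherwise $\delta>c^2\lambda>c^4/16$, and so
\[
\eta\xi\le1-c\sqrt{\lambda/\delta}+\beta\,\delta^{-3/2}\lambda^{-1/2}\le1-c^2/4+256\beta/c^7=1-c^2/8 .
\]

\paragraph*{Choice of the system.} Take a $k$-system in a graph $H$ that attains $f(\lambda,\delta)$. Let $X$ be its set of points, and put $n=|X|\le q^5$. Split the routes into subpaths with exactly $\ell=\lfloor q^\lambda\rfloor$ marks each, and discard the leftover marks. At least half of the marks remain. We keep the set $X$ unchanged. From now on, the system has $p$ routes and $m$ marks, where
\[
m=p\ell\ge dn\qquad\text{and}\qquad d=q^\delta/2 .
\]
Both $\ell$ and $d$ are $q^{\Omega(1)}$.

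\begin{lemma}\label{lem:rigid}
Let $1\le A,B\le q^{O(\eps)}$.
\begin{enumerate}
\item[(a)] Every subsystem of length $\gtrsim\ell/A$ and degree $\gtrsim d/B$ has $\gtrsim nA^{-(2+\eta)}B^{-(1+\xi)}$ points.
\item[(b)] Suppose that $m'\gtrsim m$ marks are partitioned into subsystems, called groups. Suppose that the numbers of routes of the groups sum to $\lesssim Ap$, and that their numbers of points sum to $\lesssim Bn$. Then some group has $\gtrsim nA^{-(2+\eta)}B^{-(1+\xi)}$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le a,b\le O(\eps)$. The point $(\lambda-a,\delta-b)$ stays bounded away from both axes, and there $g$ has second derivatives of size $O(1)$. By the choice of $(\lambda,\delta)$,
\[
f(\lambda-a,\delta-b)\ \ge\ f(\lambda,\delta)-(2+\eta)a-(1+\xi)b-O(\eps^2).
\]
This proves (a).

For (b), let group $i$ have $m_i$ marks, $p_i$ routes and $n_i$ points. Let $p'=\sum_ip_i$ and $n'=\sum_in_i$. Then
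\[
\sum_i\Big(m_i-\frac{m'}{2p'}\,p_i-\frac{m'}{2n'}\,n_i\Big)=0 .
\]
So some group has length at least $m'/(2p')\gtrsim\ell/A$ and degree at least $m'/(2n')\gtrsim d/B$. Apply (a) to this group.
\end{proof}

We will work at the scales
\[
\rho_i=q^{\eps+i\eps^2}\qquad(0\le i\le K),\qquad\text{where }K=\lceil(3+\eta)/\eps\rceil .
\]
They satisfy $\rho_{i+1}\lesssim\rho_i$ and $\rho_0^{4+\eta}\le\rho_K\le q^{O(\eps)}$.

\section{Removing Failures and Cycles}\label{sec:thin}

Let $\ell_*=\lfloor\ell/(8k+14)\rfloor$. A \emph{block} is a set of $\ell_*$ consecutive marks of one route. The goal of this section is the following lemma.

\begin{lemma}\label{lem:thin}
There is a preorder $\le$ on $X$ such that at least $p/2$ routes contain a block whose points $x_1,\dots,x_{\ell_*}$, in order along the route, form a chain with $|[x_1,x_{\ell_*}]|\le n/\rho_K$.
\end{lemma}

We first show that few routes are confined to small sets with few leaving edges. Let $H'$ be a subgraph of $H$. Call a route \emph{out-trapped} in $H'$ if there is a vertex set $S$ with the following three properties.
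\begin{itemize}
\item $|S\cap X|\le n/\rho_0$.
\item At most $k+1$ edges of $H'$ leave $S$.
\item Some subpath of the route lies in $H'[S]$ and contains the points of at least $\lfloor\ell_*/2\rfloor$ of its marks.
\end{itemize}
Define \emph{in-trapped} in the same way, with edges entering $S$ in place of edges leaving $S$.

\begin{lemma}\label{lem:trap}
For any $H'$, fewer than $p/10$ routes are out-trapped, and fewer than $p/10$ are in-trapped.
\end{lemma}

\begin{proof}
Suppose that at least $p/10$ routes are out-trapped. Fix one set and one subpath for each of them, and let $\M_0$ consist of the corresponding marks. Then $|\M_0|=\kappa m$ with $\kappa=\Omega(1)$. Put
\[
J=\lceil\eps^{-2}\rceil,\qquad\ell'=\lfloor\kappa\ell/(4J)\rfloor,\qquad d'=\kappa d/(4J).
\]
For $j=1,\dots,J$, we obtain $\M_j$ from $\M_{j-1}$ in two steps. First we delete the last $\ell'$ remaining marks of every route. Then we delete all marks at points that have fewer than $d'$ remaining marks. In total we delete at most $J(p\ell'+nd')\le\kappa m/2$ marks, so $\M_J\ne\emptyset$.

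Choose a point $x$ of $\M_J$ and put $X_J=\{x\}$. For $j=J,\dots,1$, consider the marks of $\M_j$ whose points lie in $X_j$. Let $\N_j$ consist of the marks of $\M_{j-1}$ that come after one of these marks on the same route. Let $X_{j-1}$ be the set of points of $\N_j$.

Every point of $X_j$ has at least $d'$ marks in $\M_j$, for $j\ge1$. Hence $\N_j$ has at least $d'|X_j|/\ell$ routes, and each of them has at least $\ell'$ marks in $\N_j$. Since $|X_J|=1$ and $|X_0|\le n$, there is a $j$ with $|X_{j-1}|\le n^{1/J}|X_j|$. For this $j$, the subsystem $\N_j$ has length at least $\ell'\gtrsim\ell$ and degree at least $d'\ell'/(\ell n^{1/J})\gtrsim d$. Lemma~\ref{lem:rigid}(a) gives $|X_{j-1}|\gtrsim n$.

On the other hand, every point of $X_{j-1}$ is reachable from $x$ in $H'$ inside a union of at most $J$ of the sets $S$. Such a union has at most $J(k+1)$ leaving edges and at most $Jn/\rho_0$ points. Lemma~\ref{lem:local} gives $|X_{j-1}|\lesssim n/\rho_0$, a contradiction.

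For in-trapped routes, we delete first marks instead of last marks, follow the routes backwards, and apply Lemma~\ref{lem:local} to the reverse of $H'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Write $M=\rho_K$, and start with $Z=\emptyset$. Suppose that deleting some set of at most $k+1$ further edges from $H\setminus Z$ destroys reachability for at least $n^2/M^3$ ordered pairs of $X$. Then add this set to $Z$ and repeat. The process stops with $|Z|\le(k+1)M^3$. For $x,y\in X$, define $x\le y$ if $x$ reaches $y$ in $H\setminus Z$.

Truncate each route just before its first edge in $Z$. By Lemma~\ref{lem:hub}, this loses $O(|Z|n)$ marks. That is $o(m)$, because $M^3=q^{O(\eps)}$ is much smaller than $d$. So all but $o(p)$ routes keep at least $\ell/2$ marks. Let $H'$ consist of the edges of $H\setminus Z$ that lie inside strongly connected components of $H\setminus Z$. By Lemma~\ref{lem:trap}, at least $p/2$ routes keep at least $\ell/2$ marks and are neither out-trapped nor in-trapped in $H'$. Fix such a route.

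Choose consecutive disjoint blocks $B_1,\dots,B_{4k+7}$ on the truncated route. The points of each block form a chain. Let $Y_i$ be the set of all vertices on walks in $H\setminus Z$ from the first point of $B_i$ to its last point. We must show that $|Y_i\cap X|\le n/M$ for some $i$. Suppose that this fails for every $i$.

\medskip\noindent\textbf{Case 1: the points of some block $B_i$ lie in one strongly connected component $C$ of $H\setminus Z$.}
Then $Y_i=C$. Let $e$ be mark number $\lfloor\ell_*/2\rfloor+1$ of $B_i$. Let $a$ and $b$ be the numbers of points in $C\cap S_e$ and in $C\setminus S_e$. Deleting the edges that leave $S_e$ destroys reachability for at least $ab$ pairs, so $ab<n^2/M^3$. Since $a+b>n/M$, we get $\min\{a,b\}\le2n/M^2\le n/\rho_0$.

In $H'$, at most $k+1$ edges leave $C\cap S_e$, and at most $k+1$ edges enter $C\setminus S_e$. The part of the block before $e$ lies in the first set, and the rest lies in the second. So the route is out-trapped or in-trapped, a contradiction.

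\medskip\noindent\textbf{Case 2: no block has all its points in one strongly connected component.}
Then the sets $Y_i$ with $i$ odd are pairwise disjoint, since a common vertex of two of them would put a block between them on a closed walk. Let $e$ be a mark of $B_{2k+4}$. There are $k+2$ odd indices on each side of $2k+4$, and at most $k+1$ edges leave $S_e$. So there are odd indices $i<2k+4<j$ such that neither $Y_i$ nor $Y_j$ contains the tail of an edge leaving $S_e$.

The first point of $B_i$ lies in $S_e$ and reaches all of $Y_i$ inside $Y_i$. Hence $Y_i\subseteq S_e$. The last point of $B_j$ lies outside $S_e$ and is reached from all of $Y_j$ inside $Y_j$. Hence $Y_j\cap S_e=\emptyset$.

Every vertex of $Y_i$ reaches every vertex of $Y_j$ in $H\setminus Z$. After the edges leaving $S_e$ are deleted, none of them does. This destroys more than $n^2/M^2$ pairs of $X$, which contradicts the choice of $Z$.
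\end{proof}

\section{The Bound on Critical Path Systems}\label{sec:main}

We now finish the proof of Theorem~\ref{thm:system}. Fix the preorder from Lemma~\ref{lem:thin}, and fix one block as in that lemma on each of at least $p/2$ routes. From now on we consider only the $\Omega(m)$ marks in these blocks. We write a mark as $(\sigma,x)$, where $\sigma$ is its block and $x$ is its point. All intervals are taken in $X$.

\subsection{Layers and large intervals}

Define the \emph{height} of $x\in X$ by $\hgt(x)=|\dn x|-|\up x|$. For $x\le z$ we have
\[
\hgt(z)-\hgt(x)=|\dn z\setminus\dn x|+|\up x\setminus\up z| .
\]
The \emph{$i$-layers} are the classes of points with a common value of $\lfloor\rho_i\hgt(x)/n\rfloor$. There are at most $3\rho_i$ of them. If $x$ and $z$ lie in one $i$-layer, then so does all of $[x,z]$.

Among the points $z\ge x$ in the $i$-layer of $x$, fix one that maximizes $|[x,z]|$ and call it $x^{(i)}$. Note that $x^{(i)}$ depends only on $x$ and $i$. We have
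\begin{equation}\label{eq:shell}
|\dn x^{(i)}\setminus\dn x|\le n/\rho_i\qquad\text{and}\qquad|\up x\setminus\up x^{(i)}|\le n/\rho_i .
\end{equation}
For a mark $(\sigma,x)$, define
\[
s_i(\sigma,x)=\max\Big\{\frac1{\rho_i},\ \frac{\text{number of points of $\sigma$ in the $i$-layer of $x$}}{\ell}\Big\}.
\]

\begin{lemma}\label{lem:fat}
All but $o(m)$ marks $(\sigma,x)$ satisfy
\begin{equation}\label{eq:fat}
|[x,x^{(i)}]|\gtrsim n\,s_i(\sigma,x)^{2+\eta}\qquad\text{for every }0\le i\le K.
\end{equation}
\end{lemma}

\begin{proof}
Let $C$ be a large constant depending only on $k$ and $c$. For an index $i$ and a power of two $s\in[1/(2\rho_i),1]$, let $\M$ be the set of marks with
\[
s\le s_i(\sigma,x)<2s\qquad\text{and}\qquad|[x,x^{(i)}]|<ns^{2+\eta}q^{-C\eps^2}.
\]
There are $O(K\log q)$ choices of $(i,s)$, so it suffices to show that $|\M|<m/\log^2q$. Suppose not.

The marks of $\M$ in any one block meet at most $3/s$ different $i$-layers. Indeed, if $s>1/\rho_i$, then each such layer contains at least $s\ell$ points of the block. Otherwise, there are only $3\rho_i\le3/s$ layers in total.

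In each $i$-layer, apply Lemma~\ref{lem:cells} to the points of $\M$ and to the chains that the blocks form on them. Group the marks of $\M$ by the cell of their point. The numbers of routes of the groups sum to $\lesssim p/s$, and their numbers of points sum to at most $n$. By Lemma~\ref{lem:rigid}(b), some cell has $\gtrsim ns^{2+\eta}$ points, where the hidden constant does not depend on $C$.

This cell lies in an interval $[w,w']$, where $w$ is a point of $\M$ and $w'$ is in the same $i$-layer. So its size is at most $|[w,w^{(i)}]|<ns^{2+\eta}q^{-C\eps^2}$. For large $C$ this is a contradiction.
\end{proof}

\subsection{Choosing a scale}

Let $J=2\lceil\eps^{-5}\rceil$, and for $0\le j\le J$ let
\[
\ell_j=\big\lfloor\tfrac12\ell_*\,q^{-j\eps^7}\big\rfloor .
\]
Then $\ell_j\gtrsim\ell$ for all $j$, and each ratio $\ell_j/\ell_{j+1}$ exceeds any fixed power of $\log q$.

Consider a mark $(\sigma,x)$ that satisfies \eqref{eq:fat} and has at least $\ell_0$ marks before it in $\sigma$. There are $\Omega(m)$ such marks. Let $x_{-j}$ be the point $\ell_j$ positions before $x$ in $\sigma$. The \emph{profile} of the mark is the table of the numbers
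\[
|[x_{-j},x^{(i)}]|\qquad(0\le i\le K,\ 0\le j\le J),
\]
each rounded down to a power of two. The number of profiles is at most a power of $\log q$. So at least $m/\Lambda$ marks share one profile $(\theta_{i,j})$, where $\Lambda$ is a power of $\log q$. We call these marks \emph{selected}.

\paragraph*{Choice of $j$.} Each $\theta_{i,j}$ lies in $[1,n]$ and is nonincreasing in $j$. The product $\prod_i\theta_{i,j}$ lies in $[1,n^{K+1}]$. So there is a $j\le J-2$ such that, with $\kappa=n^{2(K+1)/J}\le q^{O(\eps^4)}$,
\begin{equation}\label{eq:stable}
\theta_{i,j}\le\kappa\,\theta_{i,j+2}\qquad\text{for all }i .
\end{equation}
Fix this $j$.

\paragraph*{Choice of $i$.} By \eqref{eq:fat}, we have $\theta_{0,j}\gtrsim n\rho_0^{-(2+\eta)}$. On the other hand,
\[
[x_{-j},x^{(K)}]\ \subseteq\ [x_{-j},x]\cup\big(\dn x^{(K)}\setminus\dn x\big).
\]
So Lemma~\ref{lem:thin} and \eqref{eq:shell} give $\theta_{K,j}\le2n/\rho_K\le2n\rho_0^{-(4+\eta)}$. It follows that $\theta_{K,j}\le\theta_{0,j}/\rho_0$. Hence there is an $i<K$ with
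\[
\theta_{i+1,j}\le\theta_{i,j}\,\rho_0^{-1/K}=\theta_{i,j}\,q^{-\Omega(\eps^2)} .
\]
Fix this $i$, and put $\rho=\rho_i$ and $\theta=2\theta_{i+1,j}$. Since $\kappa\le q^{O(\eps^4)}$, inequality \eqref{eq:stable} gives
\begin{equation}\label{eq:gap}
\theta_{i,j+2}>\theta\qquad\text{and}\qquad\theta_{i+1,j+2}\gtrsim\theta .
\end{equation}

\subsection{Thickening the routes}

In each block, cut the marks after the first $\ell_0$ into \emph{windows} of $\ell_{j+1}$ consecutive marks, where the last window may be shorter. There are at most $2m/\ell_{j+1}\lesssim p$ windows. Discard the windows with fewer than $\ell_{j+1}/(4\Lambda)$ selected marks. At least $m/(2\Lambda)$ selected marks remain, and each remaining window has at least $3\ell_{j+2}$ of them.

For a remaining window $W$, split its selected marks into three consecutive parts of nearly equal size. Let $I_W$ be the set of points of the first part, and let $Y_W$ be the set of points of the last part. Let $u$ be the point $\ell_{j+1}$ positions before the first point of $W$. Let $v$ be the last point of $I_W$. Define the thickened window
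\[
T_W=\{z\in X:\ z\ge v\ \text{ and }\ |[u,z]|\le\theta\}.
\]

\begin{lemma}\label{lem:top}
Every remaining window $W$ has the following properties.
\begin{enumerate}
\item[(a)] $T_W\subseteq\up x\setminus\up x^{(i)}$ for every $x\in I_W$.
\item[(b)] $|T_W|\gtrsim\theta$.
\item[(c)] $|T_W|\gtrsim n\rho^{-(1+\eta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every point $x$ of $W$ lies between $\ell_{j+1}$ and $2\ell_{j+1}\le\ell_j$ positions after $u$. So $x_{-j}\le u\le x_{-(j+2)}$.

(a) Let $x\in I_W$ and $z\in T_W$. Then $z\ge v\ge x$. If $z\ge x^{(i)}$, then
\[
|[u,z]|\ge|[x_{-(j+2)},x^{(i)}]|\ge\theta_{i,j+2}>\theta
\]
by \eqref{eq:gap}. This contradicts $z\in T_W$.

(b) For $y\in Y_W$ we have $|[u,y^{(i+1)}]|\le|[y_{-j},y^{(i+1)}]|\le\theta$. Therefore
\begin{equation}\label{eq:inside}
[v,y^{(i+1)}]\subseteq T_W .
\end{equation}
The middle part has at least $\ell_{j+2}$ marks, so $v\le y_{-(j+2)}$. Hence $|T_W|\ge\theta_{i+1,j+2}\gtrsim\theta$.

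(c) Let $\sigma$ be the block containing $W$. Choose one point $y\in Y_W$ in each $(i+1)$-layer that meets $Y_W$, and write $s(y)=s_{i+1}(\sigma,y)$. Then $\sum_ys(y)\ge|Y_W|/\ell\gtrsim1$. The intervals $[y,y^{(i+1)}]$ lie in different layers, so they are disjoint. They lie in $T_W$ by \eqref{eq:inside}. Using \eqref{eq:fat}, $s(y)\ge1/\rho_{i+1}$ and $1+\eta>0$, we get
\[
|T_W|\ \gtrsim\ n\sum_ys(y)^{2+\eta}\ \ge\ n\rho_{i+1}^{-(1+\eta)}\sum_ys(y)\ \gtrsim\ n\rho^{-(1+\eta)} .\qedhere
\]
\end{proof}

\subsection{Sorting the routes into bundles}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Let $\mu=\min_W|T_W|$ and $B=n/(\rho\mu)$. Lemma~\ref{lem:top}(a) and \eqref{eq:shell} give $B\ge1$. Parts (b) and (c) of that lemma give
\begin{equation}\label{eq:B}
\theta\lesssim\frac{n}{\rho B}\qquad\text{and}\qquad B\lesssim\rho^{\eta}.
\end{equation}

Form a set $Q\subseteq X$ by including each point independently with probability $\min\{1,(C\log q)/\mu\}$, where $C$ is a large constant. By \eqref{eq:base} there are only $q^{O(1)}$ windows, so with high probability $Q$ meets every $T_W$. By \eqref{eq:shell} and Markov's inequality, we can fix such a set $Q$ that also satisfies
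\begin{equation}\label{eq:load}
\sum_{x\in X}\big|Q\cap(\up x\setminus\up x^{(i)})\big|\ \lesssim\ Bn .
\end{equation}
Assign each remaining window $W$ to one point $z\in Q\cap T_W$.

For $z\in Q$, let $X_z$ be the union of the sets $I_W$ over the windows assigned to $z$. Apply Lemma~\ref{lem:cells} to $X_z$ and to these chains $I_W$. Group the marks in the first parts of the windows by the pair consisting of $z$ and the cell of their point. We check the hypotheses of Lemma~\ref{lem:rigid}(b).
\begin{itemize}
\item The groups contain $\gtrsim m$ marks in total.
\item There are $\lesssim p$ windows, so by Lemma~\ref{lem:cells} the numbers of routes of the groups sum to $\lesssim p$.
\item If $x\in X_z$, then $z\in\up x\setminus\up x^{(i)}$ by Lemma~\ref{lem:top}(a). So by \eqref{eq:load}, the numbers of points of the groups sum to $\sum_z|X_z|\lesssim Bn$.
\end{itemize}
Hence some group has $\gtrsim nB^{-(1+\xi)}$ points.

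The points of this group lie in an interval $[w,w']$ with $w,w'\in X_z$ for some $z$. We have $w'\le z$. We also have $w\in I_W$ for some window $W$ assigned to $z$, so $u\le w$ for the point $u$ of that window. Thus the points of the group lie in $[u,z]$, which has at most $\theta$ elements because $z\in T_W$. Together with \eqref{eq:B}, this gives
\[
nB^{-(1+\xi)}\lesssim\theta\lesssim\frac n{\rho B},\qquad\text{and therefore}\qquad\rho\lesssim B^{\xi}\lesssim\rho^{\eta\xi}.
\]
By \eqref{eq:etaxi} and $\rho\ge q^\eps$, we obtain $q^{\eps c^2/8}\le q^{O(\eps^2)}$. This is false for sufficiently small $\eps$, which completes the proof.
\end{proof}

\section{A Lower Bound for Pairwise 2-\ftrs}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $N=\lfloor n/(10p^3)\rfloor$, so that $N\ge p^3$.

\paragraph*{The grid.} Take the vertices $(j,a,b)$ with $0\le j\le p$, $a\in[2p^2]$ and $b\in[2N]$. For each $i\in[p]$, add the edges
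\[
(j,a,b)\to(j+1,\,a+i,\,b+i^2)
\]
whenever both endpoints exist. We call these the edges of \emph{type} $i$. The function $h_i(j,a,b)=b-2ia+i^2j$ increases by $(i'-i)^2$ along an edge of type $i'$.

Fix $i$. From each vertex $(0,a,b)$ with $a\in[p^2]$ and $b\in[N]$, there is a path of $p$ edges of type $i$. List these $R=p^2N$ paths as $\pi_1,\dots,\pi_R$ in nonincreasing order of $h_i$. Suppose that $x\le y$ and that some path leads from the start of $\pi_x$ to the end of $\pi_y$. Then $h_i$ is constant along this path, so all its edges have type $i$. Hence $x=y$ and the path is $\pi_x$.

\paragraph*{The selectors.} For each $i$, add two new paths $s_i=u_1\to\cdots\to u_R$ and $v_1\to\cdots\to v_R=t_i$. For each $x\in[R]$, add an edge from $u_x$ to the start of $\pi_x$ and an edge from the end of $\pi_x$ to $v_x$. Let $\P=\{(s_i,t_i):i\in[p]\}$. The graph is acyclic and has at most $4(p+1)p^2N+2pR\le10p^3N\le n$ vertices. We pad it with isolated vertices.

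\paragraph*{Size of a preserver.} Let the edges $(u_x,u_{x+1})$ and $(v_{x-1},v_x)$ fail, omitting either one if it does not exist. An $s_i$--$t_i$ path must then enter the grid at the start of some $\pi_{x'}$ with $x'\le x$. It must leave the grid at the end of some $\pi_y$ with $y\ge x$. By the observation above, the only such path uses all of $\pi_x$.

Over all $i$ and $x$, these paths are edge-disjoint. So every 2-$\ftrs(G,\P)$ has at least $p\cdot R\cdot p=p^4N=\Omega(np)$ edges.
\end{proof}

\end{document}
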